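\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\bJ}{{\bf J}}
\newcommand{\bK}{{\bf K}}
\newcommand{\bt}{\boldsymbol\tau}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ex}{\mathbb E}
\begin{document}

\title{Exact results for two-dimensional spin-Peierls systems:\\
Continuity of the N\'eel transition and absence of spontaneous dimerization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The competition between antiferromagnetic and spin-Peierls order in the two-dimensional dimerized spin-$\frac12$ Heisenberg model is treated without approximation. For all positive exchange constants, we prove that the staggered magnetization is a H\"older continuous function of the couplings. It therefore vanishes continuously, with a power-law bound, everywhere on the phase boundary. The bond energies are also H\"older continuous, and they are the same in all periodic ground states. Spontaneous dimerization is thus excluded at every nonzero interchain coupling, even in coexistence with N\'eel order. The exponents are explicit but not optimal. The proof applies the Lee-Yang theorem to random complex fields, whose average is controlled by Gaussian domination.
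\end{abstract}
\maketitle

In CuGeO$_3$ the spin-Peierls (SP) state~\cite{hase} lies so close to antiferromagnetic (AF) order that light doping brings the latter out~\cite{oseroff}. The simplest description of this competition is a square array of alternating Heisenberg chains. Two basic questions about it are whether one ground state can give way to the other abruptly, and whether the bonds can stay dimerized when the alternation of the exchange is removed.

Azzouz and Bourbonnais~\cite{ab} studied this model in a Jordan-Wigner mean-field approximation. They obtained an AF--SP boundary, and an SP gap that extrapolates to a nonzero value at vanishing alternation. Quantum Monte Carlo simulations later indicated a continuous transition of the O(3) class~\cite{qmc}, and linear spin-wave theory gave a quadratic energy gain under dimerization~\cite{sirker}. Rigorous work has concentrated on the existence of AF order~\cite{dls,kls}, which was established for the uniform spin-$\frac12$ square lattice only recently, with computer assistance~\cite{chadha}. Even there, the possibility of ground states with different moments has been left open~\cite{mishra}. Continuity theorems and power-law bounds are known for the Ising model~\cite{ising}, and the quantum ferromagnet is known to have a sharp moment at low temperature~\cite{ferro}. We know of no published proof of the order of the AF--SP transition, or of the absence of dimer order on the square lattice. Here we settle both questions for all positive couplings. The results are Eqs.~(\ref{main}), (\ref{energy}) and (\ref{states}).

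We work on a torus of even side $L$ with $N=L^2$ sites. Let $\boldsymbol\sigma_x=2{\bf S}_x$, $\bt_x=(-1)^{x_1+x_2}\boldsymbol\sigma_x$ and ${\bf M}=\sum_x\bt_x$. In a staggered field $h\ge0$ the Hamiltonian is
\begin{equation}
H(\bJ,h)=\sum_b J_b\,e_b-hM^3,\qquad
e_b=\boldsymbol\sigma_x\cdot\boldsymbol\sigma_y=\tfrac12|\bt_x-\bt_y|^2-3,
\end{equation}
where $b=\{x,y\}$ runs over nearest-neighbor bonds. Horizontal bonds carry $J$ or $J'$ according to the parity of $x_1$, and vertical bonds carry $J_\perp$ or $J'_\perp$ according to the parity of $x_2$. We fix any $a\in(0,1)$ and take $\bJ=(J,J',J_\perp,J'_\perp)\in[a,1/a]^4$. The letter $C$ denotes constants that depend only on $a$.

Let $E(\bJ,h)$ be the ground state energy, $\varphi_L=-E/N$, and $\varphi=\lim_L\varphi_L$. The function $\varphi$ is convex, and cutting the torus open shows that $|\varphi_L-\varphi|\le C/L$. The staggered magnetization $m(\bJ,h)\in[0,1]$ is the right derivative of $\varphi$ in $h$. The AF phase is the region where $m(\bJ)\equiv m(\bJ,0)$ is positive. As in Ref.~\cite{ab}, the SP phase is the dimerized region where it vanishes. We write $D$ for the lattice Laplacian, with $g\cdot Dg=\sum_b(g_x-g_y)^2$ and eigenvalues $\epsilon(k)=4\sin^2(k_1/2)+4\sin^2(k_2/2)$.

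Two known results are needed. The first is the quantum Lee-Yang theorem~\cite{asano,wong}. Consider a product, in any order, of factors
\begin{equation}
e^{t\,\bt_x\cdot\bt_y},\qquad
\exp(c_1\tau^1_x+c_2\tau^2_x+ic_3\tau^3_x),\qquad
1+z_j\tau^3_x,
\label{ly}
\end{equation}
where $t\ge0$, $x$ and $y$ are neighbors, the $c_\alpha$ are real, and each factor of the last kind has its own variable $z_j$. {\it The trace of the product either vanishes identically or has no zero with all ${\rm Re}\,z_j>0$.} Indeed, after a rotation of the odd sublattice by $\pi$ about axis 1, the first factor is a Suzuki-Fisher gate and the second is an SU(1,1) matrix. The generating polynomial of each factor then has no zero in the unit polydisc, with $(1-z_j)/(1+z_j)$ as an extra variable for the third. Contraction of indices preserves this property or gives zero~\cite{wong}. The statement extends to Trotter limits by Hurwitz's theorem, and the three axes may be permuted. It also covers $e^{z\tau^3_x}=\cosh z\,(1+\tau^3_x\tanh z)$ for ${\rm Re}\,z>0$.

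In particular, Hadamard factorization gives $\Tr e^{-\beta H}\propto\prod_j(1+h^2/y_j^2)$ with real $y_j$. Hence $\varphi_L$ and $\varphi$ are concave in $h^2$ (compare Ref.~\cite{miyao}). Being also convex in $h$, they are differentiable for $h>0$, and $m_L=\partial_h\varphi_L$ converges to $m(\bJ,h)$.

The second result is Gaussian domination~\cite{dls,kls}. Every reflection through bond midpoints preserves our pattern of couplings, so that $H$ is reflection positive. Replacing $\tau^\alpha_x-\tau^\alpha_y$ by $\tau^\alpha_x-\tau^\alpha_y-f_x+f_y$ in $H$, with real $f$, therefore cannot lower the ground state energy. Since $J_b\ge a$, this gives the operator inequality
\begin{equation}
g\cdot\tau^\alpha\le H(\bJ,h)-E(\bJ,h)+\frac1{2a}\,g\cdot D^{-1}g,\qquad \alpha=1,2,3,
\label{gd}
\end{equation}
for every real $g$ with $\sum_xg_x=0$.

We first use these results to bound the fluctuations of block spins. For even $n$, let $B^\alpha_{n,x}$ be the average of $\tau^\alpha$ over the $n\times n$ square with corner $x$, and put
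\begin{equation}
Q^\alpha_n=\sum_x(B^\alpha_{n,x})^2=\tau^\alpha\cdot A_n\tau^\alpha,\qquad Q_n^\perp=Q^1_n+Q^2_n .
\end{equation}
The matrix $A_n$ has eigenvalues $A_n(k)=\prod_{i=1,2}|n^{-1}\sum_{j<n}e^{ijk_i}|^2$. They satisfy
\begin{equation}
\epsilon(k)/8\le 1-A_n(k)\le n^2\epsilon(k)/12 .
\label{An}
\end{equation}
The lower bound holds because each factor is at most $\cos^2(k_i/2)$. The upper bound follows from $1-\cos jk\le j^2(1-\cos k)$.

Suppose that a Hermitian operator $O$ obeys $\lambda O\le H-E+\gamma\lambda^2/2$ for all real $\lambda$. In any ground state, second-order perturbation theory gives $\langle O(H-E)^{-1}O\rangle\le\gamma/2$. The Cauchy-Schwarz inequality then gives $\langle O^2\rangle^2\le\frac\gamma4\langle[O,[H,O]]\rangle$. For $O=g\cdot\tau^\alpha$ and $h\le1$, the double commutator has norm at most $C|g|^2$. Taking $g=\cos kx$ and $g=\sin kx$ in Eq.~(\ref{gd}), we recover the infrared bound~\cite{kls}
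\begin{equation}
N^{-1}\Big\langle\Big|\sum_xe^{ikx}\tau^\alpha_x\Big|^2\Big\rangle\le C\epsilon(k)^{-1/2},\qquad k\ne0 .
\end{equation}
We have $\int d^2k\,A_n\epsilon^{-1/2}\le C/n$, as one sees by splitting the integral at $|k|=1/n$ and using $\int d^2k\,A_n=(2\pi/n)^2$. Therefore, as $L\to\infty$,
\begin{equation}
0\le N^{-1}\langle Q^\alpha_n\rangle-N^{-2}\langle(M^\alpha)^2\rangle\le C/n+o(1).
\label{block0}
\end{equation}
For $h>0$ the mode $k=0$ is controlled as well. The energy depends only on the length of the field vector, and $\varphi_L$ is concave in $h^2$. Thus $O=M^\alpha-Nm_L\delta_{\alpha3}$ satisfies the above hypothesis with $\gamma=N/h$, and $\langle O^2\rangle\le CN/\sqrt h$. For $0<h\le1$ it follows that
\begin{equation}
N^{-1}\langle Q^3_n\rangle\le m_L^2+C/n+o(1),\qquad
N^{-1}\langle Q^\perp_n\rangle\le C/n+o(1).
\label{block}
\end{equation}

We now come to the central step, which shows that two states of low energy cannot carry different sharp moments. Write $H=H(\bJ,0)$ and $E=E(\bJ,0)$. Fix even $n,\ell\le L$ and $\kappa>0$ with $\theta\equiv\kappa n^2\le a$. Let $\rho_1,\rho_2$ be any two states on the torus such that
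\begin{equation}
\begin{aligned}
\rho_i(H)-E&\le\eta N,&\rho_i(M^3)&=m_iN\ge0,\\
\rho_i(Q^3_n)&\le(m_i^2+v)N,\qquad&\rho_i(Q^\perp_\ell)&\le v_\perp N .
\end{aligned}
\label{hyp}
\end{equation}
{\it We claim that}
\begin{equation}
(m_1^2-m_2^2)^2\le C\,\big(v+n^2v_\perp+\eta/\kappa+\kappa n^4\ell^2\big).
\label{rigid}
\end{equation}
The idea is to add the term $\kappa Q^3_n$ to $H$. A field $2\kappa m_i$ then selects the state $\rho_i$, and two such states produce a field dependence that the Lee-Yang theorem forbids. The added term is frustrating, so the theorem does not apply to it directly. We shall instead obtain it as an average over random fields to which the theorem does apply.

Define the matrices
\begin{equation}
\Gamma_3=\theta D-2\kappa(1-A_n),\qquad
\Gamma_1=\Gamma_2=8\theta(1-A_\ell)-\theta D .
\label{cov}
\end{equation}
By Eq.~(\ref{An}) they are positive semidefinite, they annihilate constants, and $\|\Gamma_\alpha D^{-1}\Gamma_\alpha\|\le6\theta^2\ell^2$. Let $\xi^\alpha_j$, $j=1,\dots,\nu$, be independent centered Gaussian vectors with covariance $\Gamma_\alpha$. With $t=\beta/\nu$, set
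\begin{equation}
Z_\xi(h)=\Tr\prod_{j=1}^{\nu}\Big[\prod_b e^{t(J_b-\theta)\bt_x\cdot\bt_y}\;e^{thM^3}\,
e^{i\sqrt t\,\xi^3_j\cdot\tau^3}e^{\sqrt t\,\xi^1_j\cdot\tau^1}e^{\sqrt t\,\xi^2_j\cdot\tau^2}\Big].
\end{equation}
Every factor is of a kind allowed in Eq.~(\ref{ly}). For real $h$, complex conjugation of $Z_\xi(h)$ amounts to reversing $\xi^2$ and $\xi^3$. A global rotation by $\pi$ about axis 1 turns the result into $Z_\xi(-h)$. Thus $|Z_\xi(h)|^2$ coincides on the real axis with $Z_\xi(h)Z_\xi(-h)$, an even entire function of exponential type. Unless it vanishes identically, its zeros are imaginary, and so
\begin{equation}
|Z_\xi(h)|^2=c\,h^{2j_0}\prod_j(1+h^2/y_j^2),\qquad c\ge0 .
\label{prod}
\end{equation}

We evaluate this at four fields $h_i=2\kappa\sqrt{s_i}$. Assuming $m_1<m_2$, take $s_1=m_1^2$, $s_2=m_2^2$, $s_0=(s_1+s_2)/2$ and $s_3=4$. With $d=(s_2-s_1)/2$ and $d_*=4-s_0$, introduce the weights
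\begin{equation}
p_1=\frac{d_*-d}{2d_*},\quad p_2=\frac{d_*+d}{2d_*},\quad
p_3=\frac{d^2}{d_*^2},\quad p_0=1-p_3 .
\end{equation}
The combination $p_0f(s_0)+p_3f(s_3)-p_1f(s_1)-p_2f(s_2)$ is a positive multiple of the third divided difference of $f$. It vanishes for linear $f$. It is nonnegative for $f(s)=\ln(s+y^2)$, because $f'''>0$. For $Y_i=|Z_\xi(h_i)|^2$, Eq.~(\ref{prod}) therefore gives, in every realization,
\begin{equation}
Y_1^{p_1}Y_2^{p_2}\le Y_0^{p_0}Y_3^{p_3}.
\end{equation}
Now write $Y_1Y_2=(Y_1^{p_1}Y_2^{p_2})^{1/2}(Y_1^2Y_2)^{p_2/2}(Y_1Y_2^2)^{p_1/2}$. H\"older's inequality yields a relation between integer moments only:
\begin{equation}
(\Ex\,Y_1Y_2)^2\le(\Ex\,Y_0)^{p_0}(\Ex\,Y_3)^{p_3}(\Ex\,Y_1^2Y_2)^{p_2}(\Ex\,Y_1Y_2^2)^{p_1}.
\label{moments}
\end{equation}

Each moment is a trace over $R\le6$ replicas, in fields that we write as $2\kappa u_r$. The Gaussian average can be taken separately in each time step. As $\nu\to\infty$ the moment tends to $\Tr e^{-\beta\mathcal H}$, where
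\begin{equation}
\mathcal H=\sum_r\Big[H_r-\frac\theta2\sum_\alpha\tau_r^\alpha\cdot D\tau^\alpha_r-2\kappa u_rM^3_r\Big]
+\tfrac12T^3\cdot\Gamma_3T^3-\tfrac12\sum_{\alpha=1,2}T^\alpha\cdot\Gamma_\alpha T^\alpha
\end{equation}
up to a constant times $R$. Here $T^\alpha=\sum_r\pm\tau_r^\alpha$, the minus sign occurring for $\alpha=2,3$ in conjugated replicas. We insert Eq.~(\ref{cov}) and use $(\tau^\alpha_x)^2=1$. The terms in $D$ cancel within each replica, which leaves
\begin{equation}
\begin{gathered}
\mathcal H=Rc_0+\sum_r\big[H_r-E+V_r(u_r)\big]+W,\\
V(u)=\kappa(Q^3_n-2uM^3)+4\theta Q^\perp_\ell,\qquad
W=\sum_{r<r'}\sum_\alpha\pm\,\tau^\alpha_r\cdot\Gamma_\alpha\tau^\alpha_{r'} .
\end{gathered}
\end{equation}
The constant $c_0$ depends neither on $R$ nor on the fields. It drops out of Eq.~(\ref{moments}), since both sides carry a total weight of eight replicas.

The coupling $W$ between replicas costs only second order in $\theta$. To see this, note that the operators $\tau^\alpha_{r',x}$ commute with each other and with replica $r$. In each of their joint eigenspaces we may apply Eq.~(\ref{gd}) to replica $r$, with $g=\pm15\,\Gamma_\alpha\tau^\alpha_{r'}$. This $g$ has zero sum, and we obtain
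\begin{equation}
\pm\,\tau^\alpha_r\cdot\Gamma_\alpha\tau^\alpha_{r'}\le\tfrac1{15}(H_r-E)+C\theta^2\ell^2N .
\end{equation}
A given $r$ is the first index of at most 15 terms, so
\begin{equation}
\pm W\le\sum_r(H_r-E)+C\theta^2\ell^2N .
\label{W}
\end{equation}

Let $\mathcal E(u_1,\dots,u_R)$ be the lowest eigenvalue of $\mathcal H-Rc_0$. Since $Q^3_n\ge(M^3)^2/N$ and $Q_\ell^\perp\ge0$, we have $V(u)\ge-\kappa NU(u)$ with $U(u)=\max_{|z|\le1}(2uz-z^2)$. Thus $U(\sqrt{s_i})=s_i$ for $i=0,1,2$, whereas $U(\sqrt{s_3})=s_3-1$. Equation~(\ref{W}) gives
\begin{equation}
\mathcal E(u_1,\dots,u_R)\ge-\kappa N\sum_rU(u_r)-C\theta^2\ell^2N .
\label{lower}
\end{equation}
For an upper bound we use the trial state $\rho_1\otimes\rho_1\otimes\rho_2\otimes\rho_2$. By Eqs.~(\ref{hyp}) and (\ref{W}),
\begin{equation}
\mathcal E(m_1,m_1,m_2,m_2)\le-2\kappa N(s_1+s_2)+CN\delta_0,\qquad
\delta_0=\eta+\kappa v+\theta v_\perp+\theta^2\ell^2 .
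\label{upper}
\end{equation}
We take logarithms in Eq.~(\ref{moments}), divide by $2\kappa N\beta$, and let $\nu\to\infty$ and then $\beta\to\infty$. Using Eq.~(\ref{upper}) on the left and Eq.~(\ref{lower}) on the right, we find
\begin{equation}
2(s_1+s_2)-C\delta_0/\kappa\le p_0s_0+p_3(s_3-1)+p_2(2s_1+s_2)+p_1(s_1+2s_2).
\end{equation}
Because $p_0s_0+p_3s_3=p_1s_1+p_2s_2$ and $p_1+p_2=1$, the right side equals $2(s_1+s_2)-p_3$. Hence $d^2/16\le p_3\le C\delta_0/\kappa$, which proves Eq.~(\ref{rigid}).

The behavior of the order parameter follows at once. Take for $\rho_1$ and $\rho_2$ ground states of $H(\bJ,h)$ and $H(\tilde\bJ,\tilde h)$, with $0<h,\tilde h\le1$. Put $\eta_0=|\bJ-\tilde\bJ|+h+\tilde h$. Both Hamiltonians differ from $H$ by at most $C\eta_0N$ in norm, so $\eta\le C\eta_0$. By Eq.~(\ref{block}), we may take $v=C/n$ and $v_\perp=C/\ell$ as $L\to\infty$. We choose
\begin{equation}
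n=2\lceil\eta_0^{-1/12}\rceil,\qquad \ell=n^3,\qquad\kappa=n^{-11}.
\end{equation}
Each term on the right of Eq.~(\ref{rigid}) is then at most $C/n$. The condition $\theta\le a$ holds for small $\eta_0$, and otherwise the bound below is trivial. Zero fields are included by right continuity. {\it We conclude that, for all $\bJ,\tilde\bJ\in[a,1/a]^4$ and $h,\tilde h\in[0,1]$,}
\begin{equation}
\big|m(\bJ,h)^2-m(\tilde\bJ,\tilde h)^2\big|\le C\big(|\bJ-\tilde\bJ|+h+\tilde h\big)^{1/24}.
\label{main}
\end{equation}
The AF phase is therefore open. At any point $\bJ_c$ of its boundary with positive couplings,
\begin{equation}
m(\bJ_c)=0,\qquad m(\bJ)\le C|\bJ-\bJ_c|^{1/48},\qquad m(\bJ_c,h)\le Ch^{1/48}.
\end{equation}
Since $m>0$ at the uniform point~\cite{chadha,kt}, a neighborhood of that point is ordered. Equation~(\ref{main}) also bounds the error of a finite-cluster calculation. For $h=L^{-1/2}$, the square of $[\varphi_L(\bJ,h)-\varphi_L(\bJ,0)]/h$ is within $CL^{-1/48}$ of $m(\bJ)^2$.

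Turning to the dimerization, we need a bound on the bond susceptibility in a field. That the Lee-Yang property controls truncated correlations is a known principle~\cite{newman}, and Ref.~\cite{mishra} contains a related two-point inequality. We derive the form required here, which holds for arbitrary couplings $J_b\ge0$. Brackets now denote the Gibbs state at $h>0$, and $O(t)$ is the imaginary-time translate of $O$, with $0\le t\le\beta$. Let $G_{xy}(t)=\langle\tau^1_x(t)\tau^1_y\rangle$ and $G_{bb'}=\sum_{x\in b,\,y\in b'}G_{xy}(t)$. We show that
\begin{equation}
|\langle e_b(t)e_{b'}\rangle-\langle e_b\rangle\langle e_{b'}\rangle|\le C_1G_{bb'}
\label{dom}
\end{equation}
with an absolute constant $C_1$.

At each site, the four operators $X=-i\tau^1\pm\frac12\tau^2$ and $X=-i\tau^1\pm\frac12\tau^3$ span the Pauli matrices. Each $iX$ is a positive multiple of $\tau^1$ conjugated by $e^{c\tau^2}$ or $e^{c\tau^3}$ with real $c$. Place two such operators $X_1,X_2$ on the ends of $b$ at time $t$, and two more, $X_3,X_4$, on the ends of $b'$ at time $0$. We apply the Lee-Yang theorem with axis 1 in the role of axis 3, so that the field $h$ is transverse. It shows that $\langle\prod_j(1+y_jX_j)\rangle$ has no zero with all ${\rm Im}\,y_j>0$. This polynomial has real coefficients, because complex conjugation followed by a rotation by $\pi$ about axis 3 fixes the Hamiltonian and every $X$. Subtracting $\langle X_j\rangle$ from $X_j$ amounts to the substitution $y_j\to y_j/(1-y_j\langle X_j\rangle)$, which preserves the upper half plane. After this subtraction the polynomial reads
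\begin{equation}
q=1+\sum_{i<j}g_{ij}y_iy_j+\sum_{i<j<l}g_{ijl}y_iy_jy_l+g_{1234}y_1y_2y_3y_4 .
\end{equation}
Its coefficients are bounded by an absolute constant, by H\"older's inequality for traces.

A real multi-affine polynomial without zeros in the product of upper half planes satisfies $\partial_iq\,\partial_jq-q\,\partial_i\partial_jq\ge0$ at all real points~\cite{branden}. For $(i,j)=(1,3)$ the left side is $P(y_2,y_4)=\sum_{j,l\le2}r_{jl}y_2^jy_4^l$, with
\begin{equation}
\begin{gathered}
r_{00}=-g_{13},\quad r_{10}=-g_{123},\quad r_{20}=g_{12}g_{23},\quad r_{02}=g_{14}g_{34},\\
r_{11}=g_{12}g_{34}-g_{1234}+g_{14}g_{23}-g_{13}g_{24},\quad
r_{22}=g_{124}g_{234}-g_{24}g_{1234}.
\end{gathered}
\end{equation}
We use $P\ge0$ three times. First, $P(0,0)\ge0$ gives $-g_{13}\ge0$ for all 16 choices of $X_1$ and $X_3$. The average of $-g_{13}$ over these choices is the corresponding $G_{xy}(t)$. So $g_{13}$, and likewise $g_{14},g_{23},g_{24}$, are $O(G_{bb'})$. Second, $P(\pm1,0)\ge0$ gives $|g_{123}|\le r_{00}+r_{20}=O(G_{bb'})$, and by symmetry the same holds for all $g_{ijl}$. Third, the four inequalities $P(\pm1,\pm1)\ge0$ give $|r_{11}|\le r_{00}+r_{20}+r_{02}+r_{22}$. Hence $g_{1234}-g_{12}g_{34}=O(G_{bb'})$. The truncated correlation of $X_1X_2$ with $X_3X_4$ is a bounded linear combination of these quantities, and Eq.~(\ref{dom}) follows.

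The partition function depends only on the length of the field vector, so $\sum_{x,y}\int_0^\beta G_{xy}(t)\,dt=\langle M^3\rangle/h\le N/h$. Consider couplings $J_b+\lambda K_b$ with $|K_b|\le1$. By Eq.~(\ref{dom}), the second derivative of $(\beta N)^{-1}\ln\Tr e^{-\beta H}$ in $\lambda$ is at most $16C_1/h$. For any periodic pattern $K$ with $J_b\pm\lambda K_b\ge0$, it follows that
\begin{equation}
\varphi(\bJ+\lambda K,h)+\varphi(\bJ-\lambda K,h)-2\varphi(\bJ,h)\le16C_1\lambda^2/h .
\label{semi}
\end{equation}

The field can now be removed by means of $\varphi(\bJ,0)=\varphi(\bJ,h)-\int_0^hm(\bJ,u)\,du$. Let $\bK$ be a small change of the four couplings, and let $|\bK|\le h\le1$. Equation~(\ref{main}), with $a/2$ in place of $a$, gives $|m(\bJ\pm\bK,u)-m(\bJ,u)|\le Ch^{1/48}$ for $u\le h$. The second difference of $\varphi(\cdot,0)$ is therefore at most $C(|\bK|^2/h+h^{49/48})$. {\it Choosing $h=|\bK|^{96/97}$, we obtain}
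\begin{equation}
0\le\varphi(\bJ+\bK,0)+\varphi(\bJ-\bK,0)-2\varphi(\bJ,0)\le C|\bK|^{1+1/97}.
\label{energy}
\end{equation}
A convex function with this property is differentiable, and its gradient is H\"older continuous with exponent $1/97$. The ground state energy thus has no kink anywhere in the phase diagram. In particular, let $J,J'=J_0(1\pm\delta)$. The energy is even in $\delta$, so the gain per site is at most $C|\delta|^{98/97}$. The energies of the strong and weak bonds differ by at most $C|\delta|^{1/97}$.

It remains to consider ground states that break the lattice symmetries in an arbitrary periodic way. A periodic ground state is a state of the infinite lattice that is invariant under $(L_0\mathbb Z)^2$ for some even $L_0$ and has the minimal energy per site. Every such state is an average of ergodic ground states of the same period~\cite{br}. In an ergodic state $\omega$, the block spins $B^\alpha_{n,x}$ converge in mean square to the components of a vector ${\bf m}_\omega$.

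Rotate $\omega$ so that ${\bf m}_\omega$ points along axis 3. Take as $\rho_1$ its restriction to an $L\times L$ square, with $L$ a multiple of $L_0$, regarded as a state on the torus. Take as $\rho_2$ a ground state of $H(\bJ,h)$. Letting $L\to\infty$ and then $h\to0$ sends $\eta$ to zero in Eq.~(\ref{rigid}). Moreover, $v\to0$ as $n\to\infty$, and $v_\perp\to0$ as $\ell\to\infty$. We take the limits $\kappa\to0$, $\ell\to\infty$ and $n\to\infty$ in this order, and find $|{\bf m}_\omega|=m(\bJ)$.

Next let $\omega,\omega'$ be two ergodic ground states of a common period, both rotated in this way. Let $K$ have the same period, and let $e_K(\omega)$ be the value of $\sum_bK_be_b$ per site. We use $\omega$ as a trial state for $\bJ+\lambda K$, and $\omega'$ for $\bJ-\lambda K$, both in the field $h$. Equation~(\ref{semi}) gives
\begin{equation}
\lambda\,[e_K(\omega')-e_K(\omega)]\le16C_1\lambda^2/h+2\,[\varphi(\bJ,h)-\varphi(\bJ,0)-hm(\bJ)] .
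\end{equation}
The last bracket is $o(h)$. Setting $\lambda=th$, and letting $h\to0$ and then $t\to0$, gives $e_K(\omega')\le e_K(\omega)$ for every $K$, hence equality. Any two periodic states have a common period. {\it Thus, for all positive couplings,}
\begin{equation}
\begin{aligned}
|{\bf m}_\omega|&=m(\bJ)&&\text{for every ergodic ground state }\omega,\\
\omega(e_b)&=\omega'(e_b)&&\text{for all periodic ground states }\omega,\omega'\text{ and all bonds }b .
\end{aligned}
\label{states}
\end{equation}
The bond energies therefore have every lattice symmetry of the Hamiltonian. For $J=J'$ and $J_\perp=J'_\perp$ this excludes columnar, staggered, plaquette and all other periodic dimer order. It does so at every value of $J_\perp/J>0$, whether or not AF order is present.

Equation~(\ref{states}) also identifies the two usual definitions of AF order. The zero-field ground state on the torus is unique~\cite{lm}, so any of its infinite-volume limits is a periodic ground state. By the ergodic decomposition, $\sum_\alpha(B^\alpha_{n,x})^2$ tends to $m(\bJ)^2$ in expectation in such a state. Equation~(\ref{block0}) then gives
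\begin{equation}
\lim_{L\to\infty}N^{-2}\langle|{\bf M}|^2\rangle=m(\bJ)^2 .
\end{equation}
The inequality of Koma and Tasaki~\cite{kt} between long-range order and spontaneous magnetization is thus an equality in the ground state. Likewise, the smallest and largest N\'eel weights $\gamma_*$ and $\gamma^*$ of Ref.~\cite{mishra} both equal $m^2/12$. The two bounds proved there for the square-lattice Hubbard model at strong coupling then coincide.

These results can be set against the mean-field picture. In Ref.~\cite{ab} the SP gap is $\frac12|J(1+2Q)-J'(1+2Q')|$, where $Q$ and $Q'$ are the two bond amplitudes. A nonzero gap at $J'\to J$ means that these amplitudes remain unequal. By Eqs.~(\ref{energy}) and (\ref{states}), no such residual alternation occurs in the exact model at any $J_\perp,J'_\perp>0$. On the other hand, Eq.~(\ref{main}) confirms that the magnetization reaches zero continuously at the boundary, as the simulations also indicate~\cite{qmc}.

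Our exponents are far from the expected ones, namely about $0.37$ for the onset of the magnetization and $2$ for the energy gain~\cite{qmc,sirker}. In particular, Eq.~(\ref{energy}) does not show that a lattice distortion requires a finite spin-phonon coupling. Nor do we locate the phase boundary, or prove that the whole region $m=0$ is gapped. The constants are not uniform in the limit of decoupled chains.

To summarize, the two-dimensional dimerized Heisenberg model has no first-order transition at any positive values of its four couplings. Its staggered magnetization and bond energies obey explicit H\"older bounds, and its periodic ground states never dimerize spontaneously. All of this follows from Eq.~(\ref{rigid}), which forbids states of low energy with different sharp moments.

\end{document}
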